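\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ad}{ad}
\newcommand{\St}{\mathrm{St}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
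\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\p}{\mathfrak p}
\newcommand{\m}{\mathfrak m}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\rb}{\bar\rho}
\numberwithin{equation}{section}

\begin{document}
\title{On minimal Iwasawa invariants of CM fields: split case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime and $F$ a totally real field. The primes above $p$ that split in a CM quadratic extension $K/F$ force a lower bound for the minus $\lambda$-invariant of $K$. We prove that this bound is attained, with $\mu^-=0$, by infinitely many $K$ having arbitrarily prescribed completions at finitely many places, at least one prime above $p$ being split. For $F=\Q$ this answers a question of Ito. The proof rests on a $p$-adic trace formula that relates Gross's regulators of CM fields to $\cL$-invariants of Hilbert modular forms.
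\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:1}
This paper concerns the smallest value that the Iwasawa $\lambda$-invariant of a CM field can take in the presence of trivial zeros. We first fix notation. Let $p$ be an odd prime, and let $F$ be a totally real field of degree $d$. For a totally imaginary quadratic extension $K/F$, let $K_\infty=KF_\infty$ be its cyclotomic $\Z_p$-extension. We write $X_K$ for the Galois group of the maximal unramified abelian pro-$p$ extension of $K_\infty$, and $X'_K$ for its quotient by the decomposition groups above $p$. A superscript ``$-$'' denotes the part on which complex conjugation acts by $-1$, and $\lambda^-(K)$, $\mu^-(K)$ are the Iwasawa invariants of $X_K^-$.

Let $S_K$ be the set of primes of $F$ above $p$ that split in $K$, and let $r_\infty(K)$ be the number of primes of $F_\infty$ above $S_K$. If $p$ is unramified in $F$, then $r_\infty(K)=|S_K|$. The primes in $S_K$ produce the trivial zeros of the $p$-adic $L$-function of $K/F$, and correspondingly one has
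\begin{equation}\label{eq:lower}
\lambda^-(K)\geq r_\infty(K).
\end{equation}
We ask whether equality holds infinitely often.

When $S_K$ is empty, this is a problem on the indivisibility of class numbers. After the work of Hartung \cite{Ha}, it was treated with the trace formula by Horie \cite{Ho} for $F=\Q$ and by Naito \cite{Na} over totally real fields. Wiles \cite{Wi} obtained indivisibility over $\Q$ under a large class of local conditions. When $S_K$ is not empty, a $p$-adic regulator intervenes as well. For $F=\Q$ and $p$ split, equality in \eqref{eq:lower} means $\lambda_p(K)=1$. Jochnowitz \cite{Jo} and, quantitatively, Byeon \cite{By} showed that one such field gives rise to infinitely many. Ito \cite{Ito} completed the argument by showing that one of $\Q(\sqrt{1-p})$ and $\Q(\sqrt{4-p})$ is an example when $p\geq5$. The following problem is raised in \cite[Question~2]{Ito}.

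\begin{question}\label{q:ito}
Let $\Sigma_+$ and $\Sigma_-$ be disjoint finite sets of odd primes with $p\in\Sigma_+$. Are there infinitely many imaginary quadratic fields $K$ with $\lambda_p(K)=1$ in which the primes of $\Sigma_+$ split and the primes of $\Sigma_-$ are inert?
\end{question}

Theorem~1.4 of \textit{loc.~cit.}\ reduces the question to the existence of a single field. The known way of producing one requires an explicit $p$-unit and a discriminant so small that the class number is less than $p$. It therefore cannot accommodate general local conditions. Over a totally real field one would moreover need $|S_K|$ independent explicit $p$-units, and the theorem of Ferrero--Washington \cite{FW} on the vanishing of $\mu$ is no longer available. We know of no earlier result of this kind for a general $F$. Our first main result treats every $F$ and every set of local conditions.

\begin{thm}\label{thm:main}
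Let $p$ be an odd prime and $F$ a totally real field. Let $\Sigma$ be a finite set of finite places of $F$ containing those above $p$, and let $K_v$ be a quadratic \'etale $F_v$-algebra for each $v\in\Sigma$. Assume that $K_v$ is split for at least one $v\mid p$. Then there are infinitely many totally imaginary quadratic extensions $K/F$ such that $K\otimes_FF_v\cong K_v$ for all $v\in\Sigma$ and $(X'_K)^-=0$. For these fields $X_K^-$ is a free $\Z_p$-module of rank $r_\infty(K)$, so that
$$
\mu^-(K)=0\quad\text{and}\quad\lambda^-(K)=r_\infty(K).
$$
\end{thm}

Taking $F=\Q$, asking in addition that $2$ split, and inserting the resulting field into \cite[Theorem~1.4]{Ito}, we obtain the following.

\begin{cor}
Question~\ref{q:ito} has an affirmative answer for every odd prime $p$. The number of such fields with absolute discriminant less than $x$ is $\gg\sqrt x/\log x$.
\end{cor}

The vanishing of $(X'_K)^-$ is a mod $p$ form of the Gross--Kuz'min conjecture \cite{Gro,FG}, which asserts that Gross's regulator is non-zero. That conjecture was proved for abelian fields by Greenberg \cite{Gre} and in further cases in \cite{HK,Ma}. It would follow in general from the $p$-adic Schanuel conjecture, a proof of which has recently been announced \cite{OAI}. Non-vanishing does not suffice for Theorem~\ref{thm:main}, where the product of the regulator and the class number must have the least possible valuation. We make no use of transcendence theory.

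Our method is to compare an average of Gross's regulators with a quantity that can be computed in local Galois cohomology. The argument has three parts.
\begin{enumerate}
\item Express the condition $(X'_K)^-=0$ through the valuation of the class number times the regulator (Proposition~\ref{prop:criterion}).
\item Show that certain sums of these products converge $p$-adically to sums of products of $\cL$-invariants of Hilbert modular forms (Theorem~\ref{thm:trace}).
\item Arrange that only one modular form contributes, and that its $\cL$-invariants have the least possible valuation (Proposition~\ref{prop:seed}).
\end{enumerate}

Stating the result of the second part requires more notation. Let $S=\{\p_1,\dots,\p_r\}$ be a non-empty set of primes of $F$ above $p$. Put $F_j=F_{\p_j}$ and $F_S=\prod_jF_j$, with ring of integers $\cO_S$. Set
$$
o_j=\ord_{\p_j},\qquad \ell_j=\log_p\circ\,\Nm_{F_j/\Q_p},\qquad \ell_j(F_j^\times)=p^{n_j}\Z_p,
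$$
where $\log_pp=0$. We also view $o_j$ and $\ell_j$ as functions on $F_S^\times$. Suppose that $S\subset S_K$, and choose an $F$-embedding $K\to F_j$ for each $j$. The elements of $K$ of relative norm one that are units outside $S$ form a group of rank $r$. If $u_1,\dots,u_r$ are independent in this group, then
$$
\cR_S(K):=\det(\ell_j(u_i))/\det(o_j(u_i))
$$
does not depend on any choice. For $S=S_K$ it is Gross's regulator, up to normalization.

Let $\pi$ be a Hilbert cusp form of parallel weight two and trivial central character whose component at $\p_j$ is the Steinberg representation. Its $p$-adic Galois representation is locally an extension of $1$ by the cyclotomic character. The extension class $q_j(\pi)\in\widehat{F_j^\times}\otimes_{\Z_p}\overline\Q_p$ is defined up to a scalar, and we put $\cL_j(\pi)=\ell_j(q_j(\pi))/o_j(q_j(\pi))$.

Let $B$ be a totally definite quaternion algebra over $F$ that is split at $S$, and let $G=B^\times/F^\times$, viewed as an algebraic group. We identify $G(F_S)$ with $\PGL_2(F_S)$. Choose uniformizers $\varpi_j\in F_j$, and put
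$$
a(y)=\diag(y,1),\qquad A_0=a(\cO_S^\times),\qquad \varpi=\varpi_1\cdots\varpi_r,\qquad t=a(\varpi).
$$
We call a compact open subgroup $W\subset G(\A_f^S)$ \emph{small} if $G(F)\cap g(WC)g^{-1}=1$ for all $g\in G(\A_f)$ and all compact subgroups $C\subset G(F_S)$. Let $h:W\backslash G(\A_f^S)/W\to\Z_p$ have finite support. For $m\geq1$, let $\cP_m$ be the set of $G(F)$-orbits of pairs $(\gamma,x)\in G(F)\times G(\A_f)/WA_0$ with
$$
(x^{-1}\gamma x)_S\in t^mA_0\quad\text{and}\quad h(\gamma,x):=h\big((x^{-1}\gamma x)^S\big)\neq0.
$$
This set is finite, and a lift of $\gamma$ to $B$ generates a CM field $F(\gamma)$ in which $S$ splits. Finally, let $I_1\subset G(F_S)$ be the standard Iwahori subgroup.

\begin{thm}\label{thm:trace}
Assume that $W$ is small, and that every automorphic representation $\pi$ of $G$, trivial at infinity, with $h\pi^{WI_1}\neq0$ is Steinberg at all places of $S$. Then
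$$
\lim_{m\to\infty}\ \sum_{(\gamma,x)\in\cP_m}h(\gamma,x)\,\cR_S(F(\gamma))=\sum_\pi\tr\big(h\mid\pi^{WI_1}\big)\prod_{j=1}^r\cL_j(\pi),
$$
where the limit is $p$-adic and the sum on the right runs over these $\pi$.
\end{thm}

An element $\gamma$ exhibits only one $p$-unit of $F(\gamma)$. The others are detected by an action of $\Z^r$ on $\cP_m$: the regulator is the mean, over an orbit, of one continuous function that does not depend on the field.

\begin{remark}
Theorem~\ref{thm:main} does not give a positive proportion of fields. The prime $2$ is excluded throughout, and no other assumption on $p$ is made. In particular, $p$ may be $3$ or $5$, and it may ramify in $F$.
\end{remark}

\subsection{Outline}
Section~\ref{sec:2} contains the criterion for $(X'_K)^-=0$, which is essentially due to Federer--Gross \cite{FG}.

In Section~\ref{sec:3} we prove Theorem~\ref{thm:trace}. The limit over periodic points is a $p$-adic analogue of Bowen's equidistribution theorem \cite{Bo}. Cup products of the $\ell_j$ are also used to express Gross's regulator in the work of Dasgupta--Spie\ss{} \cite{DS}. On the spectral side we follow the argument of Greenberg--Stevens \cite{GS}; see \cite{GR} for related formulas over totally real fields.

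In Section~\ref{sec:4} we construct a modular form without congruences. We use the auxiliary primes of Ramakrishna \cite{Ra} and Taylor \cite{Ta2}, as Khare \cite{Kh} did, together with level raising \cite{Ri,Ta1}. Full proofs are included since we allow every odd $p$. Section~\ref{sec:5} chooses the test function and deduces Theorem~\ref{thm:main}.

\section{Gross's regulator}\label{sec:2}
The purpose of this section is to reduce Theorem~\ref{thm:main} to an inequality between valuations. We write $h_K^-$ for the relative class number of $K/F$, and $v_p$ for the valuation with $v_p(p)=1$.

\begin{prop}\label{prop:criterion}
The inequality \eqref{eq:lower} holds for every $K$. Suppose that $S=S_K$ and
$$
v_p\big(h_K^-\,\cR_S(K)\big)\leq n_1+\dots+n_r.
$$
Then $(X'_K)^-=0$, and $X_K^-$ is free of rank $r_\infty(K)$ over $\Z_p$.
\end{prop}

\begin{proof}
Let $K_n$ be a layer above which the primes dividing $p$ no longer split. The minus part of its unit group is finite, so class field theory identifies $\Hom(G_{K_n},\Q_p)^-$ with $\Hom((\cO_{K_n}\otimes\Z_p)^\times,\Q_p)^-$. The homomorphisms that are multiples of $\log_p\circ\,\Nm$ at each prime above $p$ form a subspace of dimension $r_\infty(K)$. They become unramified over $K_\infty$. Restriction to $K_\infty$ is injective on the minus part, and \eqref{eq:lower} follows.

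Let $\Gamma=\Gal(K_\infty/K)$, and let $K'$ be the abelian extension of $K$ with $\Gal(K'/K_\infty)=(X'_K)_\Gamma$. Complex conjugation acts trivially on $\Gamma$, so $\Gal(K'/K)^-=(X'_K)^-_\Gamma$. Let $C$ and $C'$ be the $p$-parts of the class groups of $\cO_K$ and $\cO_K[1/p]$, and put $\mathcal U=(\cO_K[1/p]^\times\otimes\Z_p)^-$. At a prime above $p$, the universal norms from the cyclotomic $\Z_p$-extension form the kernel of $\log_p\circ\,\Nm$. The non-split primes contribute only to plus parts. Hence class field theory gives exact sequences
\begin{gather*}
\mathcal U\xrightarrow{(\ell_j)}\bigoplus_jp^{n_j}\Z_p\to(X'_K)^-_\Gamma\to C'^-\to0,\\
\mathcal U\xrightarrow{(o_j)}\Z_p^r\to C^-\to C'^-\to0.
\end{gather*}
Our hypothesis implies $\cR_S(K)\neq0$. Comparing orders, we find that $(X'_K)^-_\Gamma$ has length $v_p(h_K^-\cR_S(K))-\sum_jn_j$. It is therefore zero, and so is $(X'_K)^-$ by Nakayama's lemma. Thus $X_K^-$ is a quotient of the minus part of the free $\Z_p$-module on the primes of $K_\infty$ above $p$. That minus part has rank $r_\infty(K)$, and we conclude by \eqref{eq:lower}.
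\end{proof}

\section{A $p$-adic trace formula}\label{sec:3}
In this section we prove Theorem~\ref{thm:trace} and keep its notation. A continuous function $\Phi$ is defined in Section~\ref{sec:31}. We sum it over periodic points in Section~\ref{sec:32}, and we pair it with Steinberg forms in Sections~\ref{sec:33} and~\ref{sec:34}.

\subsection{The function $\Phi$}\label{sec:31}
Put $n(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ and $N_0=n(\cO_S)$. For $n\geq1$, let $N_n^-$ be the group of lower unipotent matrices congruent to $1$ modulo $\varpi^n$, and let $I_n=N_n^-A_0N_0=N_0A_0N_n^-$. Consider the profinite sets
$$
Y=G(F)\backslash G(\A_f)/W,\qquad\widetilde Z=Y/N_0,\qquad Z=Y/A_0N_0.
$$
As $W$ is small, compact subgroups of $G(F_S)$ act freely on $Y$. In particular, $Y$ is a finite union of free $I_1$-orbits, and the $A_0$-bundle $\widetilde Z\to Z$ has a continuous section $\xi$, which we fix.

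For $y\in F_S^\times\cap\cO_S$, the rule $\sigma_y(xN_0)=xa(y)^{-1}N_0$ defines a self-map of $\widetilde Z$, and $\sigma_y\sigma_{y'}=\sigma_{yy'}$. Let $\sigma_i$ be the map induced by $\sigma_{\varpi_i}$ on $Z$. On both $\widetilde Z$ and $Z$, the preimages of $x$ are the distinct points $xn(b)a(\varpi_i)$ with $b\in\cO_S/\varpi_i$. The usual Hecke operator at $\p_i$ is therefore
\begin{equation}\label{eq:U}
(U_if)(z)=\sum_{\sigma_iz'=z}f(z').
\end{equation}
Define continuous functions $c_i:Z\to\varpi_i\cO_S^\times$ and $b_{ji}:Z\to p\Z_p$ by
$$
\sigma_{c_i(z)}\xi(z)=\xi(\sigma_iz),\qquad b_{ji}=\ell_j\circ c_i.
$$
Since $A_0$ acts freely on $\widetilde Z$, we have $c_i(z)c_l(\sigma_iz)=c_l(z)c_i(\sigma_lz)$. Hence
\begin{equation}\label{eq:cocycle}
b_{ji}+b_{jl}\circ\sigma_i=b_{jl}+b_{ji}\circ\sigma_l.
\end{equation}
We let $\Phi\in C(Z,\Z_p)$ be the cup product of these $r$ cocycles:
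$$
\Phi=\sum_{\tau\in\mathfrak S_r}\sgn(\tau)\prod_{j=1}^r b_{j,\tau(j)}\circ\sigma_{\tau(j+1)}\circ\dots\circ\sigma_{\tau(r)}.
$$

The next lemma will be used on both sides of the trace formula. In it, $E$ is a finite extension of $\Q_p$, and $Z'$ is either $Z$ or a finite set with commuting self-maps $\sigma_i$ and an equivariant map to $Z$. We pull $b_{ji}$ and $\Phi$ back to $Z'$, and define $U_i$ on $C(Z',E)$ by \eqref{eq:U}.

\begin{lemma}\label{lem:koszul}
Let $f,f_1,\dots,f_r\in C(Z',E)$ and $\alpha_{ji}\in E$ satisfy
\begin{equation}\label{eq:deform}
U_i(b_{ji}f)=\alpha_{ji}f-(U_i-1)f_j\qquad(1\leq i,j\leq r).
\end{equation}
If $f^*$ is a linear form on $C(Z',E)$ with $f^*\circ U_i=f^*$ for all $i$, then $f^*(\Phi f)=\det(\alpha_{ji})f^*(f)$.
\end{lemma}

\begin{proof}
Put $D_{ji}g=U_i(b_{ji}g)$. From the projection formula $g\cdot U_lg'=U_l((g\circ\sigma_l)g')$ we get
$$
(D_{ji}U_l+U_iD_{jl})g=U_iU_l\big((b_{ji}\circ\sigma_l+b_{jl})g\big),
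$$
which is symmetric in $i$ and $l$ by \eqref{eq:cocycle}. Let $e_1,\dots,e_r$ be the standard basis of $E^r$. On $C(Z',E)\otimes\bigwedge E^r$, consider
$$
\partial=\sum_i(U_i-1)\otimes e_i,\qquad D_j=\sum_iD_{ji}\otimes e_i,
$$
where $e_i$ acts by left multiplication. The symmetry gives $D_j\partial=-\partial D_j$. Both operators commute with right multiplication by $\bigwedge E^r$. Condition \eqref{eq:deform} reads $D_jf=f\otimes\sum_i\alpha_{ji}e_i-\partial f_j$. By induction,
$$
D_1\cdots D_rf\equiv\det(\alpha_{ji})f\otimes e_1\wedge\dots\wedge e_r\pmod{\operatorname{im}\partial}.
$$
By the projection formula, the left side is $U_1\cdots U_r(\Phi f)\otimes e_1\wedge\dots\wedge e_r$. Now apply $f^*$, which vanishes on the image of $\partial$.
\end{proof}

\subsection{Periodic points}\label{sec:32}
Let $V_n$ be the space of $E$-valued functions on the finite set $Y/I_n$, and let $U=U_1\cdots U_r$. The union of the $V_n$ is dense in $C(Z,E)$. Recall that
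$$
I_nt^mI_n=\bigsqcup_{b\in\cO_S/\varpi^m}n(b)t^mI_n\quad\text{and}\quad UV_{n+1}\subset V_n.
$$
The function $h$ acts by $hf(x)=\sum_{g\in G(\A_f^S)/W}h(g)f(xg)$, and it commutes with the $U_i$.

\begin{lemma}\label{lem:diag}
Let $m,n\geq1$ and $g\in I_nt^mI_n$. There is $k\in I_n$, unique up to right multiplication by $A_0$, such that $k^{-1}gk\in t^mA_0$.
\end{lemma}

\begin{proof}
We work at one prime. As $g\in N_0t^mA_0N_n^-$, it is represented by an integral matrix $\left(\begin{smallmatrix}a&b\\c&1\end{smallmatrix}\right)$ with $\varpi\mid a$, $\varpi^n\mid c$, and determinant of valuation $m$. By Hensel's lemma, it has an eigenvalue $\alpha$ of valuation $m$ and a unit eigenvalue. The columns of $k=\left(\begin{smallmatrix}1-\alpha&b\\-c&1-\alpha\end{smallmatrix}\right)\in I_n$ are corresponding eigenvectors. Any other choice differs from $k$ by a diagonal element of $I_n$.
\end{proof}

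\begin{prop}\label{prop:fixed}
The set $\cP_m$ is finite. For $\psi\in V_n$, acting by multiplication, one has
$$
\tr(hU^m\psi\mid V_n)=\sum_{(\gamma,x)\in\cP_m}h(\gamma,x)\psi(x).
$$
\end{prop}

\begin{proof}
Let $H$ be the product of $h$ and the characteristic function of $I_nt^mI_n$. The group $G(F)$ acts freely on $G(\A_f)/WI_n$. So the diagonal entry of $hU^m\psi$ at $x\in Y/I_n$ is the finite sum $\psi(x)\sum_{\gamma\in G(F)}H(x^{-1}\gamma x)$. By Lemma~\ref{lem:diag}, the orbits of pairs $(\gamma,xWI_n)$ with $H(x^{-1}\gamma x)\neq0$ correspond bijectively to the elements of $\cP_m$.
\end{proof}

Let $(\gamma,x)\in\cP_m$ and $K=F(\gamma)$. Since $\gamma^2\neq1$, the centralizer of $\gamma$ in $G$ is the torus $T=K^\times/F^\times$. We call the set of classes of the pairs $(\gamma,\tau x)$, for $\tau\in T(\A_f)$, the \emph{packet} of $(\gamma,x)$. The packets partition $\cP_m$. The weight $h(\gamma,x)$ and the isomorphism class of $K$ are constant on each of them.

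\begin{prop}\label{prop:packet}
Let $P$ be a packet with field $K$. Then $v_p(|P|)\geq v_p(h_K^-)$, and
$$
\sum_{(\gamma,x)\in P}\Phi(x)=|P|\,\cR_S(K).
$$
\end{prop}

\begin{proof}
The packet is in bijection with $T(F)\backslash T(\A_f)/T_x$, where $T_x=T(\A_f)\cap xWA_0x^{-1}$ is compact. The torsion in the group of ideals of $K$ modulo ideals of $F$ is killed by $2$, and it contains the image of $T_x$. Hence $T(F)\backslash T(\A_f)/T_x$ surjects onto the minus part of the $p$-class group of $K$. This gives the first claim.

We have $T(F_S)=x_Sa(F_S^\times)x_S^{-1}$. So $\sigma_i(\gamma,x)=(\gamma,xa(\varpi_i)^{-1})$ defines an action of $\Z^r$ on $P$, and the map $P\to Z$ is equivariant. It suffices to show that $\Phi$ has mean $\cR_S(K)$ on the orbit $Z'$ of a given $(\gamma,x)$.

Let $\Omega$ be the group of $y\in F_S^\times$ with $xa(y)=x$ in $Y$. Such a $y$ comes from an element of $T(F)$ that lies in a compact subgroup of $T(\A_f^S)$. If $\beta\in K^\times$ represents this element, then $\beta/\bar\beta$ is a unit outside $S$ of norm one, and $y$ is its image under the embeddings $K\to F_j$ determined by $x_S$. Moreover $Z'=F_S^\times/\Omega\cO_S^\times$, so $\Omega$ has rank $r$. There is thus a matrix $(\alpha_{ji})$ of determinant $\cR_S(K)$ such that each homomorphism
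$$
\lambda_j=\ell_j-\sum_i\alpha_{ji}o_i
$$
vanishes on $\Omega$.

For $z\in Z'$ there is a unique lift $y(z)\in F_S^\times/\Omega$ with $\xi(z)=xa(y(z))^{-1}N_0$. By the definition of $c_i$, it satisfies $y(\sigma_iz)=y(z)c_i(z)$. Putting $f_j(z)=\lambda_j(y(z))$, we obtain $b_{ji}=\alpha_{ji}+f_j\circ\sigma_i-f_j$ on $Z'$. As $\sigma_i$ is bijective on $Z'$, this is \eqref{eq:deform} with $f=1$. We conclude by Lemma~\ref{lem:koszul}, taking for $f^*$ the sum over $Z'$.
\end{proof}

\subsection{Deformations of Steinberg forms}\label{sec:33}
We fix an isomorphism $\mathbb C\cong\overline\Q_p$ and denote the cyclotomic character by $\epsilon$. Uniformizers correspond to arithmetic Frobenius elements. We identify an infinite-dimensional automorphic representation $\pi$ of $G$ with its Jacquet--Langlands transfer to $\PGL_2$. It has an irreducible Galois representation $\rho_\pi$ of determinant $\epsilon$, and $\tr\rho_\pi(\Frob_v)$ is the eigenvalue of $T_v$ for almost all $v$. This representation is compatible with the local Langlands correspondence at all finite places, including those above $p$ \cite{Ca1,Ta1,Sk}. In particular, $o_j(q_j(\pi))\neq0$ when $\pi_{\p_j}$ is the Steinberg representation $\St$.

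The Iwahori invariants of $\St$ form a line, on which the $U$-operator acts by $1$ and the Atkin--Lehner element by $-1$. We take $E$ to contain all embeddings of the $F_j$, and so large that $V_1=\bigoplus_\pi M_\pi$, where $M_\pi$ is a model of $\pi^{WI_1}$. We also assume that the corresponding $\rho_\pi$ are defined over $E$.

\begin{prop}\label{prop:GS}
Suppose that $\pi$ is Steinberg at all places of $S$, and let $f\in M_\pi$. Then there are $f_1,\dots,f_r\in C(Z,E)$ for which \eqref{eq:deform} holds with $(\alpha_{ji})=\diag(\cL_1(\pi),\dots,\cL_r(\pi))$.
\end{prop}

\begin{proof}
Fix $j$, and put $\kappa_k=\exp(k\ell_j)$ for $k\in\Z_p$. Let $\cV(k)$ be the module of continuous functions $g:\widetilde Z\to\cO_E$ with $g(xa(u))=\kappa_k(u)^{-1}g(x)$ for $u\in\cO_S^\times$. Pullback by $\xi$ identifies it with $C(Z,\cO_E)$. Under this identification, $U_i(k):=\kappa_k(\varpi_i)U_i$ becomes
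\begin{equation}\label{eq:twisted}
g\longmapsto U_i\big(\exp(kb_{ji})g\big).
\end{equation}

We first recall the facts from Hida theory \cite{Hi} that we need, with their proofs in our setting. Let $\Lambda=\cO_E[[p\Z_p]]$, viewed as a ring of analytic functions of $k$ through $[x]\mapsto\exp(kx)$. The definition of $\cV$ makes sense over any finite quotient of $\Lambda$, with the character $[\ell_j]$. Over such a quotient, the forms of a given large level $n$ form a finite free module that is compatible with base change, and $U$ maps level $n+1$ to level $n$. Hence $e=\lim U^{n!}$ exists. In the limit we obtain a finite free $\Lambda$-module $\mathbf V\subset C(Z,\Lambda)$ that specializes to $e\cV(k)$ for every $k$, and $e\cV(0)\otimes E=eV_1$.

Let $\nu>0$ be divisible by $p-1$. Then $e\cV(-\nu)$ consists of classical forms of weight $2\nu+2$ at the embeddings above $\p_j$ and of weight $2$ at the others. To see this, consider algebraic automorphic forms of level $WI_1$ with values in $\bigotimes_{F_j\to E}(\operatorname{Sym}^{2\nu}\cO_E^2\otimes\det^{-\nu})$, and normalize $U_j$ on them by the factor $\Nm(\varpi_j)^\nu$. Taking the lowest weight coordinate is a Hecke-equivariant map to $\cV(-\nu)$. Modulo the maximal ideal of $\cO_E$, its image consists of all forms of level $1$. Its kernel is then killed by $U$, because $\Nm(\varpi_j)^\nu a(\varpi_j)$ acts by non-units on the other weight lines. So the map is an isomorphism on ordinary parts.

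Suppose that an eigenform in $e\cV(k)$, for such a $k=-\nu$, has $U_i(k)$-eigenvalue $a_i$. By local-global compatibility and weak admissibility, its Galois representation is ordinary at $\p_i$, with semisimplification
\begin{equation}\label{eq:ordinary}
\delta\oplus\epsilon\delta^{-1},\qquad\delta(y)=\kappa_k(y)^{-1}a_i^{o_i(y)}\quad(y\in F_i^\times).
\end{equation}

Now let $R$ be the henselian local ring of germs of $E$-analytic functions at $k=0$. By strong multiplicity one, the operators $T_v$ cut out a direct summand $\mathbf M$ of $\mathbf V\otimes_\Lambda R$ with special fibre $M_\pi$. The Hecke algebra of $(G(\A_f^S),W)$ acts absolutely irreducibly on $M_\pi$. By Burnside's theorem and Nakayama's lemma, it generates $\operatorname{End}_R(\mathbf M)$. The operators $T_v$ and $U_i(k)$ commute with it, so they act on $\mathbf M$ by scalars $t_v(k)$ and $a_i(k)$, with $a_i(0)=1$. These scalars are integral over $\Lambda$. They converge on a common disc, since each can be read off from one coordinate of one basis vector.

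The weights $-\nu$ are Zariski dense in this disc. Hence the $t_v(k)$ are the Frobenius traces of a continuous pseudocharacter \cite[Proposition~7.1.1]{Ch}. As $\rho_\pi$ is absolutely irreducible, this is the trace of a deformation $\widetilde\rho$ of $\rho_\pi$ over $E[[k]]$ \cite{Ny}. By density, its trace on $G_{F_i}$ is given by \eqref{eq:ordinary} with $a_i=a_i(k)$. So $\widetilde\rho|_{G_{F_i}}$ is reducible over $E((k))$, and it has a saturated stable line. This line reduces to the unique stable line of $\rho_\pi|_{G_{F_i}}$, and therefore carries the character $\epsilon\delta^{-1}$.

It follows that $q_i(\pi)$ lifts to $H^1(F_i,(E[k]/k^2)(\epsilon\delta^{-2}))$. Its cup product with $\delta'=\frac{d\delta}{dk}\big|_{k=0}$ thus vanishes. By the local reciprocity law, this means $\delta'(q_i(\pi))=0$. Since $\delta'=a_i'(0)o_i-\ell_j|_{F_i^\times}$, we get $a_j'(0)=\cL_j(\pi)$, and $a_i'(0)=0$ for $i\neq j$.

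Finally, lift $f$ to $\mathbf M$, and write the lift as $f+kf_j$ modulo $k^2$. By \eqref{eq:twisted},
$$
U_i\big((1+kb_{ji})(f+kf_j)\big)\equiv(1+ka_i'(0))(f+kf_j)\pmod{k^2}.
$$
The coefficient of $k$ is \eqref{eq:deform}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:trace}}\label{sec:34}
Let $M$ be the sum of the $M_\pi$ with $hM_\pi\neq0$. Then $hV_1\subset M$, and each $U_i$ is the identity on $M$. For $g\in V_n$, the element $hU^mg$ of $M$ is therefore independent of $m\geq n$. The operators $h$ and $U$ do not increase the supremum norm, so we obtain a bounded map
$$
\Theta=\lim_mhU^m:C(Z,E)\to M.
$$
It satisfies $\Theta U_i=\Theta$ and $\Theta|_M=h$. Choose a basis $(g_a)$ of $M$ adapted to the $M_\pi$, and write $\Theta=\sum_ag_a^*(\cdot)g_a$. For $\psi\in V_n$ and $m\geq n$, the operator $hU^m\psi$ maps $V_n$ into $M$. Proposition~\ref{prop:fixed} then gives
$$
\sum_{(\gamma,x)\in\cP_m}h(\gamma,x)\psi(x)=\sum_ag_a^*(\psi g_a).
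$$
Both sides are bounded linear forms in $\psi$, uniformly in $m$. So for every continuous $\psi$ the left side converges to the right side. Take $\psi=\Phi$. By Proposition~\ref{prop:packet}, the left side is $\sum h(\gamma,x)\cR_S(F(\gamma))$. By Proposition~\ref{prop:GS} and Lemma~\ref{lem:koszul}, we have $g_a^*(\Phi g_a)=g_a^*(g_a)\prod_j\cL_j(\pi)$ for $g_a\in M_\pi$. The numbers $g_a^*(g_a)$ with $g_a\in M_\pi$ add up to $\tr(h\mid M_\pi)$. \qed

\section{A modular form without congruences}\label{sec:4}
From now on, $\Sigma$ and the $K_v$ are as in Theorem~\ref{thm:main}, and $S$ is the set of $v\mid p$ for which $K_v$ is split. We fix a finite place $v_0\notin\Sigma$. Our aim here is to construct the form that will be the only one to contribute to the trace formula.

\subsection{The residual representation}
We take the residual representation from an elliptic curve.

\begin{lemma}\label{lem:curve}
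There is a semistable modular elliptic curve $\cE/F$ with the following properties.
\begin{enumerate}
\item It has split multiplicative reduction at all places of $\Sigma\cup\{v_0\}$.
\item At each bad place, the valuation of its Tate parameter is prime to $p$.
\item Its Tate parameter $q_j$ at $\p_j$ satisfies $\ell_j(q_j)\in p^{n_j}\Z_p^\times$.
\item The image of the representation $\rb$ on $\cE[p]$ contains $\SL_2(\F_p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For non-zero $s\in\cO_F$, let $\cE_s$ be the curve $y^2+xy=x^3+s$. It has $c_4=1$ and discriminant $-s(1+432s)$, so it is semistable. If $v\mid s$, the reduction is split multiplicative, and the Tate parameter is given by a power series in $-s+s^2\Z[[s]]$. This series permutes the uniformizers of $F_v$. The uniformizers generate $F_j^\times$, so $\ell_j$ maps one of them to a generator of $p^{n_j}\Z_p$. Hence there is a coset of an ideal of $\cO_F$ on which (1) and (3) hold and $\ord_v(s)=1$ for $v\in\Sigma\cup\{v_0\}$.

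We count the $s$ in this coset whose conjugates are bounded by $H$. For a prime $v$, at most $O(H^d/\Nm v^3)$ of them have $v^3\mid s(1+432s)$, uniformly in $v$. By the usual sieve, the discriminant is cube-free for a positive proportion of $s$, and then (2) holds.

The map $s\mapsto j(\cE_s)$ has degree $2<p+1$, so it does not factor through $X_0(p)$. The $s$ for which $\cE_s[p]$ is reducible thus form a thin set, which has density zero \cite[\S13.1]{Se2}. An irreducible subgroup of $\GL_2(\F_p)$ of order divisible by $p$ contains $\SL_2(\F_p)$ \cite[Proposition~15]{Se1}, and inertia at $v_0$ supplies an element of order $p$. Finally, only finitely many $j$-invariants of elliptic curves over $F$ fail to be modular \cite[Theorem~5]{FLS}.
\end{proof}

Let $\cN\supset\Sigma\cup\{v_0\}$ be the set of bad places of $\cE$. For $v\in\cN$ we have
\begin{equation}\label{eq:local}
\rb|_{G_{F_v}}\cong\eta_v\otimes\begin{pmatrix}\bar\epsilon&*\\0&1\end{pmatrix},
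\end{equation}
where $\eta_v$ is unramified of order at most $2$, and trivial for $v\in\Sigma\cup\{v_0\}$. The class $*$ is the Kummer class of the Tate parameter, so it is non-zero. By Chebotarev's theorem, we may fix a place $w\notin\cN$, of residue characteristic greater than $2d+1$, such that
\begin{equation}\label{eq:w}
\Nm w\equiv-1\pmod p,\qquad\tr\rb(\Frob_w)\neq0.
\end{equation}
We call a cuspidal representation $\pi$ of $\PGL_2(\A_F)$ a \emph{lift} if it has parallel weight two and $\rho_\pi$ reduces to $\rb$.

\begin{lemma}\label{lem:rigid}
Let $\pi$ be a lift. Then $\pi_w$ is unramified. If $v\in\cN$, and $\pi_v$ has an Iwahori fixed vector or is a twist of $\St$, then $\pi_v\cong\St\otimes\eta_v$.
\end{lemma}

\begin{proof}
The image of inertia at $w$ is a pro-$p$ group, so it is generated by one element. If this element were not $1$, its leading term would be an eigenvector of $\ad\rb(\Frob_w)$ with eigenvalue $\Nm w\equiv-1$. This is excluded by \eqref{eq:w}.

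Let $v\in\cN$, and suppose that $\pi_v$ is unramified. For $v\nmid p$, this contradicts Lemma~\ref{lem:curve}(2). For $v\mid p$, the representation $\rho_\pi$ is crystalline with weights $0$ and $1$, so $\rb$ has a finite flat model \cite{Ki}. Every model of $\Z/p\Z$ receives a generic isomorphism from the constant group, and dually for $\mu_p$. Pulling back and pushing out, we obtain an extension of $\Z/p\Z$ by $\mu_p$ over $\cO_{F_v}$. Its Kummer class is a unit, again contradicting Lemma~\ref{lem:curve}(2).

Hence $\pi_v\cong\St\otimes\eta$ with $\eta^2=1$. Then $\eta$ reduces to the unique one-dimensional quotient of \eqref{eq:local}, so $\eta=\eta_v$.
\end{proof}

\subsection{Auxiliary primes}
A place $v\notin\cN$ is \emph{admissible} if $\rb(\Frob_v)$ is conjugate to $\diag(-1,1)$. Then $\Nm v\equiv-1\pmod p$, and \eqref{eq:local} holds with $\eta_v=1$ and $*=0$.

Put $\fg=\ad^0\rb$. For $v$ admissible or in $\cN$, let $\fn_v\subset\fb_v\subset\fg$ be the strictly upper triangular and the upper triangular matrices in a basis as in \eqref{eq:local}. Let $L_v$ be the image of $H^1(F_v,\fn_v)$ in $H^1(F_v,\fg)$. Its annihilator $L_v^\perp$ is the kernel of $H^1(F_v,\fg(1))\to H^1(F_v,(\fg/\fb_v)(1))$. For a finite set $Q$ of admissible places, let $H_Q\subset H^1(F,\fg)$ consist of the classes that lie in $L_v$ for $v\in\cN\cup Q$ and are unramified elsewhere. Let $H_Q^\perp\subset H^1(F,\fg(1))$ be the dual Selmer group.

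\begin{lemma}\label{lem:selmer}
There is a finite set $Q$ of admissible places with $H_Q=0$.
\end{lemma}

\begin{proof}
For $v\in\cN\cup Q$ we have $\fn_v\cong\F_p(1)$. The module $\fg/\fn_v$ is an extension of $\F_p(-1)$ by $\F_p$. It is non-split for $v\in\cN$, and $\F_p(-1)$ is non-trivial for $v\in Q$. In both cases $h^0(F_v,\fg/\fn_v)=1$. The long exact sequence and the local Euler characteristic formula show that $\dim L_v-h^0(F_v,\fg)$ is $[F_v:\Q_p]$ if $v\mid p$, and $0$ otherwise. At each real place, $h^0(F_v,\fg)=1$. The Greenberg--Wiles formula \cite[Theorem~8.7.9]{NSW} now gives $\dim H_Q=\dim H_Q^\perp$.

Suppose that $\phi\in H_Q$ and $\psi\in H_Q^\perp$ are non-zero, and put $F'=F(\cE[p])$. We claim that both classes restrict non-trivially to $G_{F'}$. The inertia group $J$ at $v_0$ is a Sylow $p$-subgroup of $\Gal(F'/F)$, and a generator $u$ satisfies $(u-1)\fg=\fb_{v_0}$. Therefore the maps
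$$
H^1(\Gal(F'/F),\fg)\to H^1(J,\fg)\to\Hom(J,\fg/\fb_{v_0})
$$
are injective, and the same holds for $\fg(1)$. Classes satisfying the local condition at $v_0$ have zero image, which proves the claim. Since $\fg$ is irreducible, $\phi$ and $\psi$ restrict to surjective homomorphisms on $G_{F'}$.

Let $c$ be a complex conjugation. Choose a basis with $\rb(c)=\diag(-1,1)$, and write $\fg=\fn\oplus\ft\oplus\fn^-$ accordingly. The $\tau\in G_{F'}$ for which $\phi(\tau c)=\phi(\tau)+\phi(c)$ has zero $\ft$-component form a coset of a subgroup of index $p$. So do those for which $\psi(\tau c)$ has zero $\fn^-$-component. As $p>2$, some $\tau$ avoids both cosets. Chebotarev's theorem, applied to $\tau c$, yields an admissible $v\notin Q$ with $\phi_v\neq0$ and $\psi_v\notin L_v^\perp$.

If $\phi'\in H_{Q\cup\{v\}}$, global reciprocity gives $\langle\phi'_v,\psi_v\rangle=0$. Since $L_v$ is a line, $\phi'_v=0$. Thus $H_{Q\cup\{v\}}$ is a subspace of $H_Q$ that does not contain $\phi$, and we conclude by induction on the dimension.
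\end{proof}

\subsection{Level raising}\label{sec:43}
Let $\Pi(Q)$ be the finite set of lifts $\pi$ that satisfy $\pi_v\cong\St\otimes\eta_v$ for $v\in\cN\cup Q$ and are unramified at all other finite places.

In the rest of the paper, every quaternion algebra is split at $w$, and the level at $w$ is the pro-unipotent radical of the Iwahori subgroup. Any such level is small. Indeed, the relevant intersections with $G(F)$ are finite $l$-groups, where $l$ is the residue characteristic of $w$. An element of order $l$ in $G(F)$ would place an $l$-th root of unity in a quadratic extension of $F$, which is impossible as $l>2d+1$.

We write $\m$ for the ideal generated by $p$ and the $T_u-\tr\rb(\Frob_u)$, where $u$ runs over the places outside $\cN$ and outside the level under consideration. Functions that factor through the reduced norm satisfy $T_u^2=(\Nm u+1)^2$. Taking $u\neq w$ as in \eqref{eq:w}, we see that they vanish after localization at $\m$, both in characteristic zero and modulo $p$. In particular, only lifts contribute to such a localization.

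\begin{lemma}\label{lem:raise}
The set $\Pi(Q)$ is non-empty for every finite set $Q$ of admissible places.
\end{lemma}

\begin{proof}
The curve $\cE$ gives an element of $\Pi(\emptyset)$. Suppose that $\Pi(Q)\neq\emptyset$, and let $v\notin Q$ be admissible. Take $B$ ramified exactly at infinity, at $Q$, and, if parity requires it, at $v_0$. As level, take $G(F_u)$ at the ramified places $u$, the Iwahori subgroup at the remaining places of $\cN$, the above group at $w$, and $\PGL_2(\cO_{F_u})$ elsewhere. Let $\cA\neq0$ be the localization at $\m$ of the $\Z_p$-valued forms of this level. Define $\cA^-$ in the same way with Iwahori level at $v$, keeping only the $(-1)$-eigenspace of the Atkin--Lehner element $\omega_v$.

Consider $\iota=1-\omega_v:\cA\to\cA^-$. A form modulo $p$ in the kernel of $\iota$ is invariant under $\PGL_2(F_v)$. By strong approximation it factors through the reduced norm, so it is zero. Thus $\iota$ is injective modulo $p$.

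The levels are small, so both modules are self-dual under the pairing $\sum_xf(x)g(x)$. One computes $\iota^*\iota=2(\Nm v+1-T_v)$, which is not invertible on $\cA$ because $v$ is admissible. Hence $\iota$ is not an isomorphism, and $\cA^-$ has larger rank than $\cA$. A representation unramified at $v$ contributes equally to the two ranks. So some lift $\pi$ occurring in $\cA^-$ is ramified at $v$, and the sign of $\omega_v$ forces $\pi_v\cong\St$. By Lemma~\ref{lem:rigid}, it belongs to $\Pi(Q\cup\{v\})$.
\end{proof}

\begin{prop}\label{prop:seed}
If $H_Q=0$, then $\Pi(Q)$ has exactly one element $\pi_0$, and $\cL_j(\pi_0)\in p^{n_j}\Z_p^\times$ for all $j$.
\end{prop}

\begin{proof}
Let $\T$ be the $\Z_p$-subalgebra of $\prod_{\pi\in\Pi(Q)}\overline\Q_p$ generated by the $T_u$. By Lemma~\ref{lem:raise}, it is a finite flat local $\Z_p$-algebra with residue field $\F_p$. By \cite{Ca2}, the $\rho_\pi$ come from a single deformation $\rho:G_F\to\GL_2(\T)$ of $\rb$. For $v\in\cN\cup Q$, the identity
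$$
\big(\rho(g)-\eta_v\epsilon(g)\big)\big(\rho(g')-\eta_v(g')\big)=0\qquad(g,g'\in G_{F_v})
$$
holds for each $\rho_\pi$, and hence over $\T$. Choose $g'$ with $\rb(g')\neq\eta_v(g')$. The image of $\rho(g')-\eta_v(g')$ then contains a basis vector, on which $G_{F_v}$ acts by $\eta_v\epsilon$. Thus $\rho|_{G_{F_v}}$ has the shape \eqref{eq:local}, with $\epsilon$ in place of $\bar\epsilon$.

If $\T\neq\Z_p$, there is a surjection $\T\to\F_p[x]/(x^2)$. As $\T$ is generated by traces, the resulting deformation is non-trivial. Its class lies in $H_Q$ by the previous paragraph, a contradiction. So $\T=\Z_p$, and $\Pi(Q)=\{\pi_0\}$ by strong multiplicity one.

We may now take $q_j(\pi_0)\in\widehat{F_j^\times}$ to be the extension class of $\rho|_{G_{F_j}}$. Modulo $p$, it is a non-zero multiple of the class of $q_j$. By Lemma~\ref{lem:curve}, $o_j(q_j(\pi_0))$ is a unit and $\ell_j(q_j(\pi_0))$ generates $p^{n_j}\Z_p$.
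\end{proof}

\section{Vanishing of $(X'_K)^-$}\label{sec:5}
It remains to choose a test function that imposes the local conditions and isolates $\pi_0$. Fix $Q$ with $H_Q=0$. Let $B$ be ramified exactly at infinity, at $Q$, at the $v\in\Sigma$ for which $K_v$ is a field, and, if parity requires it, at $v_0$. For a representation $\pi$ occurring on $G$, we write $\pi_v^B$ for its component on $G(F_v)$.

\begin{lemma}\label{lem:test}
Let $v\in\Sigma$ be such that $K_v$ is a field. There are an open subgroup $W_v\subset G(F_v)$ and an element $g_v$ normalizing it with the following properties.
\begin{enumerate}
\item Every $g\in g_vW_v$ satisfies $F_v(g)\cong K_v$.
\item If $\pi$ is a lift occurring on $G$ and $\tr(g_v\mid(\pi_v^B)^{W_v})\neq0$, then $\pi_v^B$ is trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
Embed $K_v$ in $B_v$. For (2), it suffices by Lemma~\ref{lem:rigid} to show that $\pi_v^B$ is one-dimensional.

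Suppose that $v\nmid2$. The three quadratic extensions of $F_v$ are then distinguished by the non-trivial square class in their norm groups. Let $W_v$ be the kernel of the reduced norm $G(F_v)\to F_v^\times/F_v^{\times2}$, and let $g_v\in K_v^\times$ have non-square norm. Then (1) holds. So does (2), since $W_v$ is normal with abelian quotient.

Suppose that $v\mid2$. Let $F_v'\subset B_v$ be an unramified quadratic extension, equal to $K_v$ if $K_v$ is unramified. Let $C$ be the Sylow $p$-subgroup of $F_v'^\times/F_v^\times$, which is finite. If $K_v$ is ramified, let $g_v$ be a uniformizer of $K_v$ and put $W_v=W'$. Otherwise, take $g_v\in F_v'^\times/F_v^\times$ outside $C$ and put $W_v=CW'$. Here $W'$ is an open normal subgroup of $G(F_v)$. The isomorphism class of $F_v(g)$ is locally constant for $g\neq1$, so (1) holds once $W'$ is sufficiently small.

Assume that $\dim\pi_v^B>1$. Then $\rho_\pi|_{G_{F_v}}$ is irreducible, and by \eqref{eq:local} inertia acts through a $p$-group. So this representation is induced from a tame character of $F_v'^\times$. Its determinant is unramified, so on units the character factors through $F_v'^\times/F_v^\times$, and it is non-trivial on $C$. We apply the tame Jacquet--Langlands correspondence \cite[\S56]{BH}. It shows that $\pi_v^B$ is induced from a character of the index two subgroup $F_v^\times\cO_{B_v}^\times$ that is non-trivial on $C$. Such a representation has no $C$-fixed vector, and uniformizers of $B_v$ have trace zero on it. In both cases the trace in (2) vanishes.
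\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We define $W=\prod_{v\notin S}W_v$ and local functions $h_v$ as follows. Unless stated otherwise, $h_v$ is the characteristic function of $W_v$.
\begin{itemize}
\item If $v\in\Sigma$ and $K_v$ is a field, then $W_v$ is given by Lemma~\ref{lem:test}, and $h_v$ is the characteristic function of $g_vW_v$.
\item At the other finite places where $B$ ramifies, $W_v=G(F_v)$.
\item At the remaining $v\in\cN\setminus S$, the group $W_v$ is the Iwahori subgroup. If such a $v$ lies in $\Sigma$, then $h_v$ is the characteristic function of $W_v\diag(\varpi_v,1)W_v$.
\item At $w$ the level is as in Section~\ref{sec:43}, and elsewhere $W_v=\PGL_2(\cO_{F_v})$.
\end{itemize}
The $T_u$ generate a finite $\Z_p$-algebra of endomorphisms of $V_1$. So the projector onto the localization at $\m$ is a polynomial $h'$ in the $T_u$ with coefficients in $\Z_p$. The convolution $h=h'*\bigotimes_vh_v$ is $\Z_p$-valued.

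If $h\pi^{WI_1}\neq0$, then $\pi$ is a lift, and it is Steinberg at $S$ by Lemma~\ref{lem:rigid}. Thus Theorem~\ref{thm:trace} applies. If moreover $\tr(h\mid\pi^{WI_1})\neq0$, then Lemmas~\ref{lem:rigid} and~\ref{lem:test} show that $\pi\in\Pi(Q)$, so $\pi=\pi_0$. The trace on $\pi_0$ is a product of local traces. All of them are $1$, except at $w$, where an unramified principal series has a two-dimensional space of $W_w$-invariants. Grouping the terms into packets $P$, with weights $h(P)\in\Z_p$ and fields $K_P$, we obtain
$$
\lim_{m\to\infty}\sum_{P\subset\cP_m}h(P)\,|P|\,\cR_S(K_P)=2\prod_{j=1}^r\cL_j(\pi_0).
$$
By Proposition~\ref{prop:seed}, the right side has valuation $n_1+\dots+n_r$. For large $m$, some term on the left therefore has valuation at most this number. By Proposition~\ref{prop:packet}, its field $K=K_P$ satisfies
$$
v_p\big(h_K^-\,\cR_S(K)\big)\leq n_1+\dots+n_r.
$$

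Since $h(P)\neq0$, we have $K\otimes_FF_v\cong K_v$ for all $v\in\Sigma$. When $K_v$ is a field, this is Lemma~\ref{lem:test}(1). When $K_v$ is split, it follows from Lemma~\ref{lem:diag}, whose proof applies at any place. In particular $S_K=S$, and Proposition~\ref{prop:criterion} shows that $K$ has all the required properties.

Finally, suppose that finitely many such fields have been found. For each of them, add a new place to $\Sigma$, and prescribe there an \'etale algebra different from its completion. The above argument then produces a further field.
\end{proof}

\begin{thebibliography}{NSW}
\bibitem[Bo]{Bo} R.~Bowen, \emph{Periodic points and measures for Axiom A diffeomorphisms}, Trans. Amer. Math. Soc. 154 (1971).
\bibitem[BH]{BH} C.~Bushnell and G.~Henniart, \emph{The local Langlands conjecture for $\GL(2)$}, Springer, 2006.
\bibitem[By]{By} D.~Byeon, \emph{Imaginary quadratic fields whose Iwasawa $\lambda$-invariant is equal to $1$}, Acta Arith. 120 (2005).
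\bibitem[Ca1]{Ca1} H.~Carayol, \emph{Sur les repr\'esentations $l$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ec. Norm. Sup. 19 (1986).
\bibitem[Ca2]{Ca2} H.~Carayol, \emph{Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet}, Contemp. Math. 165 (1994).
\bibitem[Ch]{Ch} G.~Chenevier, \emph{Familles $p$-adiques de formes automorphes pour $\GL_n$}, J. Reine Angew. Math. 570 (2004).
\bibitem[DS]{DS} S.~Dasgupta and M.~Spie\ss, \emph{On the characteristic polynomial of the Gross regulator matrix}, Trans. Amer. Math. Soc. 372 (2019).
\bibitem[FG]{FG} L.~Federer and B.~Gross, \emph{Regulators and Iwasawa modules}, Invent. Math. 62 (1981).
\bibitem[FW]{FW} B.~Ferrero and L.~Washington, \emph{The Iwasawa invariant $\mu_p$ vanishes for abelian number fields}, Ann. of Math. 109 (1979).
\bibitem[FLS]{FLS} N.~Freitas, B.~V.~Le Hung and S.~Siksek, \emph{Elliptic curves over real quadratic fields are modular}, Invent. Math. 201 (2015).
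\bibitem[GR]{GR} L.~Gehrmann and G.~Rosso, \emph{Big principal series, $p$-adic families and $\cL$-invariants}, arXiv:2005.12799.
\bibitem[Gre]{Gre} R.~Greenberg, \emph{On a certain $l$-adic representation}, Invent. Math. 21 (1973).
\bibitem[GS]{GS} R.~Greenberg and G.~Stevens, \emph{$p$-adic $L$-functions and $p$-adic periods of modular forms}, Invent. Math. 111 (1993).
\bibitem[Gro]{Gro} B.~Gross, \emph{$p$-adic $L$-series at $s=0$}, J. Fac. Sci. Univ. Tokyo 28 (1981).
\bibitem[Ha]{Ha} P.~Hartung, \emph{Proof of the existence of infinitely many imaginary quadratic fields whose class number is not divisible by $3$}, J. Number Theory 6 (1974).
\bibitem[Hi]{Hi} H.~Hida, \emph{On nearly ordinary Hecke algebras for $\GL(2)$ over totally real fields}, Adv. Stud. Pure Math. 17 (1989).
\bibitem[HK]{HK} M.~Hofer and S.~Kleine, \emph{On the Gross order of vanishing conjecture for large vanishing orders}, arXiv:2102.01573.
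\bibitem[Ho]{Ho} K.~Horie, \emph{A note on basic Iwasawa $\lambda$-invariants of imaginary quadratic fields}, Invent. Math. 88 (1987).
\bibitem[Ito]{Ito} A.~Ito, \emph{On certain infinite families of imaginary quadratic fields whose Iwasawa $\lambda$-invariant is equal to $1$}, Acta Arith. 168 (2015). Numbering as in arXiv:1212.1392.
\bibitem[Jo]{Jo} N.~Jochnowitz, \emph{A $p$-adic conjecture about derivatives of $L$-series attached to modular forms}, Contemp. Math. 165 (1994).
\bibitem[Kh]{Kh} C.~Khare, \emph{On isomorphisms between deformation rings and Hecke rings}, Invent. Math. 154 (2003).
\bibitem[Ki]{Ki} M.~Kisin, \emph{Crystalline representations and $F$-crystals}, Progr. Math. 253, Birkh\"auser, 2006.
\bibitem[Ma]{Ma} A.~Maksoud, \emph{On the rank of Leopoldt's and Gross's regulator maps}, arXiv:2201.08203.
\bibitem[Na]{Na} H.~Naito, \emph{Indivisibility of class numbers of totally imaginary quadratic extensions and their Iwasawa invariants}, J. Math. Soc. Japan 43 (1991); erratum, 46 (1994).
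\bibitem[NSW]{NSW} J.~Neukirch, A.~Schmidt and K.~Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.
\bibitem[Ny]{Ny} L.~Nyssen, \emph{Pseudo-repr\'esentations}, Math. Ann. 306 (1996).
\bibitem[OAI]{OAI} OpenAI, preprint on the $p$-adic Schanuel conjecture, December 2026, as reported in arXiv:2612.39936.
\bibitem[Ra]{Ra} R.~Ramakrishna, \emph{Deforming Galois representations and the conjectures of Serre and Fontaine--Mazur}, Ann. of Math. 156 (2002).
\bibitem[Ri]{Ri} K.~Ribet, \emph{Congruence relations between modular forms}, Proc. ICM (Warsaw, 1983).
\bibitem[Se1]{Se1} J.-P.~Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. 15 (1972).
\bibitem[Se2]{Se2} J.-P.~Serre, \emph{Lectures on the Mordell--Weil theorem}, Vieweg, 1989.
\bibitem[Sk]{Sk} C.~Skinner, \emph{A note on the $p$-adic Galois representations attached to Hilbert modular forms}, Doc. Math. 14 (2009).
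\bibitem[Ta1]{Ta1} R.~Taylor, \emph{On Galois representations associated to Hilbert modular forms}, Invent. Math. 98 (1989).
\bibitem[Ta2]{Ta2} R.~Taylor, \emph{On icosahedral Artin representations, II}, Amer. J. Math. 125 (2003).
\bibitem[Wi]{Wi} A.~Wiles, \emph{On class groups of imaginary quadratic fields}, J. Lond. Math. Soc. 92 (2015).
\end{thebibliography}
\end{document}
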